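\documentclass[12pt, a4paper, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sZ}{\mathsf{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\sloppy
\title[Non-rigidity of typical GIETs]{On the non-rigidity of typical generalized IETs and circle maps with breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a Lebesgue-typical interval exchange transformation of genus at least two, and let $b$ be any boundary vector whose entries have non-zero sum. We construct a continuum of piecewise analytic generalized interval exchanges with boundary $b$, all topologically conjugate to $T$, such that the conjugacy between any two of them is singular and not quasisymmetric. The same holds for circle maps with breaks, for almost every rotation number and position of the breaks, as soon as two of the breaks have the sign of the total break. Hence the assumption of zero mean non-linearity cannot be removed from the rigidity theory of these maps.
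\end{abstract}
\maketitle

\section{Introduction}

A \emph{generalized interval exchange transformation} (GIET) is a right-continuous bijection of $I=[0,1)$ made of finitely many increasing diffeomorphic branches. It is an \emph{interval exchange transformation} (IET) if the branches are translations, and an \emph{affine IET} (AIET) if they are affine. These maps are Poincar\'e maps of flows on surfaces, and each has a \emph{genus}. Circle diffeomorphisms with \emph{breaks}, that is, with finitely many jumps of the derivative, are examples of genus one.

The model for their theory is Herman's rigidity theorem \cite{He}: for almost every rotation number, a topological conjugacy between smooth circle diffeomorphisms is differentiable. For GIETs there is a $C^1$ invariant that must be matched, the \emph{boundary} $\mathcal B(f)$ of S.~Marmi, P.~Moussa and J.-C.~Yoccoz \cite{MMY12} (see \S\ref{sc:boundary}). For a circle map, its entries are the \emph{sizes} $\log Df(p^+)-\log Df(p^-)$ of the breaks $p$. The sum of the entries is
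\[ \Sigma=-\int_I D\log Df, \]
the opposite of the \emph{mean non-linearity}. The known results divide according to this number.

\begin{itemize}
\item If $\Sigma=0$, renormalizations approach AIETs. S.~Ghazouani and C.~Ulcigrai \cite{GU} proved rigidity for typical rotation numbers in genus two when $\mathcal B(f)=0$. For circle maps with any number of breaks, it is due to K.~Cunha and D.~Smania \cite{CS} for bounded combinatorics, and to P.~Berk and F.~Trujillo \cite{BT} for typical combinatorics. The latter work also covers a class of GIETs of higher genus. F.~Trujillo \cite{Tr}, addressing a question of \cite{MMY10}, showed that the affine models are unique: a typical rotation number and a central-stable log-slope vector determine a single AIET.
\item If $\Sigma\neq0$, renormalizations approach piecewise M\"obius maps \cite{KV,GK}. K.~Khanin, S.~Koci\'c and E.~Mazzeo \cite{KKM} proved that circle maps with one break are $C^1$-rigid for almost every rotation number. Tools for extending the one-break theory to several breaks were developed in \cite{GK,Te}. N.~Goncharuk, I.~Gorbovickis and M.~Yampolsky \cite{GGY1,GGY2} recently obtained hyperbolicity and rigidity results for circle maps with several breaks and for GIETs, assuming bounded type, bounded geometry and a small boundary.
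\end{itemize}

These works lead to one question: \emph{for almost every rotation number, do the topological conjugacy class and the boundary of a minimal smooth GIET determine its $C^1$ conjugacy class?} We show that, in higher genus, the answer is negative for every boundary with $\Sigma\ne0$.

\begin{theorem}\label{thm:giet}
Let $\pi$ be an irreducible permutation of genus at least two. For a.e. IET $T=(\pi,\lambda)$ and every boundary vector $b$ whose entries have sum $\Sigma\neq0$, there is a family of GIETs, of the cardinality of the continuum, with the following properties.
\begin{enumerate}[(i)]
\item Each map $f$ of the family is topologically conjugate to $T$, has boundary $b$, and satisfies $D\log Df=-\Sigma$ on every branch.
\item The unique conjugacy between two distinct maps of the family has zero derivative almost everywhere and is not quasisymmetric.
\end{enumerate}
\end{theorem}

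Let $\T=\R/\mathbb Z$. We say that a circle map $f$ with $\kappa$ breaks has \emph{type} $(\rho,\beta,\sigma)\in\T\times\T^\kappa\times(\R\setminus\{0\})^\kappa$ if some orientation-preserving homeomorphism $h$ satisfies $f(h(x))=h(x+\rho)$, and the breaks of $f$ are the points $h(\beta_i)$, with sizes $\sigma_i$. Maps of the same type are usually called \emph{break-equivalent}.

\begin{theorem}\label{thm:circle}
Let $\kappa\ge2$. For a.e. $(\rho,\beta)\in\T\times\T^\kappa$ the following holds. Suppose that $\Sigma=\sigma_1+\dots+\sigma_\kappa\neq0$ and that at least two of the $\sigma_i$ have the sign of $\Sigma$. Then there is a continuum of maps of type $(\rho,\beta,\sigma)$, with $D\log Df=-\Sigma$ outside the breaks, no two of which are $C^1$-conjugate. For any two of them, the conjugacy matching their breaks has zero derivative almost everywhere, and is neither quasisymmetric nor H\"older continuous.
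\end{theorem}

Thus the theorem of \cite{KKM} fails already for two breaks of the same sign, however small. Any map with the given data is $C^1$-conjugate to at most one member of the family, so none of them is rigid. Moreover, our examples lie in a finite-dimensional space of piecewise analytic maps, so there are pairs among them that are arbitrarily close. Some condition on the signs is needed in Theorem \ref{thm:circle}, by \cite{KKM}. We do not settle the case where $\kappa\geq2$ and exactly one break has the sign of $\Sigma$.

Singular conjugacies were previously obtained for circle maps that are \emph{not} break-equivalent, see e.g. \cite{AM}. For one break, K.~Khanin and S.~Koci\'c \cite{KK} showed that $C^1$-rigidity fails for an exceptional set of rotation numbers. The exponentially small intervals produced by large partial quotients of one parity, which they exploit, also appear in our proof.

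As in \cite{DY,BFKT}, we describe a map by the \emph{conformal measure} $m$ obtained by pulling back Lebesgue measure under the conjugacy with $T$. If $\Sigma=0$, this measure solves a linear equation, and uniqueness of the solution is the phenomenon proved in \cite{Tr}. If $\Sigma\neq0$, the equation is non-linear. A typical $T$ has infinitely many scales at which it consists mostly of long cylinders. We show that at each such scale there are two places where $m$ can concentrate, and that a solution concentrated at one of them stays there under deformation. A continuation argument in the style of Leray and Schauder \cite{LS}, starting from a piecewise affine map with one extra break, then realizes every sequence of choices.

\section{GIETs, Rauzy--Veech induction and conformal measures}

The first three subsections collect known facts; see \cite{Vi,MMY10} for details. The last two contain the lemmas on conformal measures that we need.

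\subsection{Combinatorial data and boundary}\label{sc:boundary}

Let $\A$ be an alphabet with $d\geq2$ letters. An IET $T=(\pi,\lambda)$ exchanges intervals $I_\alpha$ of lengths $\lambda_\alpha$. The irreducible permutation $\pi$ consists of a top and a bottom row, which give the order of the intervals before and after applying $T$. We identify $\R^\A$ with the functions that are constant on each $I_\alpha$.

The entry $(\alpha,\alpha')$ of the antisymmetric matrix $\Omega_\pi$ is $1$ if $\alpha'$ follows $\alpha$ in the top row and precedes it in the bottom row, and is $0$ if the two letters have the same order in both rows. The space $H_\pi=\Omega_\pi\R^\A$ has dimension $2g$, where $g$ is the genus. It carries the symplectic form $\langle\Omega_\pi x,v\rangle=x\cdot v$.

The endpoints $0=u_0<\dots<u_d=1$ of the intervals $I_\alpha$ fall into classes, one for each singularity of a suspension of $T$. For a function $\varphi$ with one-sided limits and a class $p$, put
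\[ (\partial\varphi)_p=\sum_{u_i\in p}\big(\varphi(u_i^+)-\varphi(u_i^-)\big),\qquad \varphi(0^-)=\varphi(1^+)=0. \]
The boundary of a GIET is $\mathcal B(f)=\partial\log Df$. The restriction of $\partial$ to $\R^\A$ has kernel $H_\pi$, and its image is the set of vectors with zero sum \cite[\S3]{MMY12}.

\subsection{Rauzy--Veech induction}

Assume that $T$ satisfies Keane's condition. Then every interval is visited by all sufficiently long orbit segments. The induction produces first return maps to intervals $I^n=\bigcup_\alpha I^n_\alpha$ shrinking to $0$, with permutations $\pi^n$. The iterates of $I^n_\alpha$ before its return to $I^n$ are the \emph{floors} of a \emph{tower of level $n$}. The floors of level $n$ partition $I$.

We write $S_j\varphi=\sum_{i<j}\varphi\circ T^i$. For $x\in I^n$, we denote by $S(n)\varphi(x)$ the Birkhoff sum up to the first return to $I^n$. Let $\Var\varphi$ be the sum of the variations of $\varphi$ on the intervals $I_\alpha$. Since floors are disjoint,
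\begin{equation}\label{eq:osc}
|S_j\varphi(x)-S_j\varphi(y)|\le\Var\varphi
\end{equation}
if $x,y\in I^n_\alpha$ and $j$ is at most their return time. If $\varphi$ extends continuously to the closure of each $I_\alpha$, then $\partial S(n)\varphi=\partial\varphi$ up to relabelling the classes \cite[\S3]{MMY12}.

Each step of the induction is an arrow of the Rauzy diagram. In a \emph{top} arrow, the last letter of the top row wins, and the last letter of the bottom row loses and is moved, in the bottom row, to just after the winner. \emph{Bottom} arrows are symmetric. An arrow acts on $\R^\A$ by adding the coordinate of the winner to that of the loser. We denote by $B_\gamma$ the matrix of a path $\gamma$, and by $B_{n,n'}$ that of the path of $T$ from level $n$ to level $n'$. The entries of $B_{n,n'}$ count the passages of the towers of level $n'$ through those of level $n$. These matrices restrict to symplectic isomorphisms between the spaces $H_\pi$.

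\subsection{The Oseledets splitting}\label{sc:oseledets}

Fix a Rauzy class. The natural extension of the induction acts on triples $(\pi,\lambda,\tau)$, where the lengths $\lambda$ and the suspension data $\tau$ are taken up to scale and vary independently. It is conservative and ergodic for a measure equivalent to Lebesgue measure \cite{Ve}, \cite[\S1.5]{MMY10}. The forward path depends only on $(\pi,\lambda)$, and the backward path only on $(\pi,\tau)$.

After Zorich's acceleration, the cocycle is log-integrable for a finite invariant measure \cite{Zo}, and it has no zero exponents on $H_\pi$ \cite{Fo}. Hence, almost everywhere, $H_\pi=E^s(\pi,\lambda)\oplus E^u(\pi,\tau)$ with both spaces invariant and Lagrangian, and the sums
\[ C^+(\pi,\lambda)=\sum_{n\ge0}\big\|B_{0,n}^{-1}\big\|_{H/E^s},\qquad C^-(\pi,\tau)=\sum_{n\ge0}\|B_{-n,0}\|_{H/E^u} \]
are finite. Here the norms are those of the induced maps between quotient spaces. Indeed, these norms decay exponentially in Zorich time, while the lengths and norms of the individual Zorich steps grow subexponentially.

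We also use the \emph{twisting} property proved by A.~Avila and M.~Viana \cite{AV}: for any Lagrangian subspaces $L,L'\subset H_\pi$, there is a loop $\gamma$ at $\pi$ with $B_\gamma L\cap L'=\{0\}$. It extends at once to isotropic subspaces. By first applying a loop with positive matrix to $L$, we may take $B_\gamma$ positive.

\subsection{Conformal measures}

Fix $\Sigma>0$ and an IET $T$ satisfying Keane's condition. Let $\cP$ be the compact convex set of probability measures on $[0,1]$, with the weak topology. A \emph{family of potentials} is a family of functions
\begin{equation}\label{eq:family}
\varphi_\nu(x)=\psi(x)+\chi_\nu(x)-\Sigma\,\nu([0,x]),\qquad \nu\in\cP,
\end{equation}
where $\psi$ is a fixed right-continuous step function and $\chi_\nu\in\R^\A$ depends continuously on $\nu$. We fix a bound $V$ for $\Var\varphi_\nu$. The family is \emph{bounded} if there are $N$, $K$ and infinitely many $n$ such that
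\begin{equation}\label{eq:bounded}
B_{n,n+N}\text{ is positive}\qquad\text{and}\qquad |S(n)\varphi_\nu|\le K\ \text{ for all }\nu\in\cP.
\end{equation}
This is modelled on the Bounded Central Condition of \cite{TU,Tr}. From now on, the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $T$ and on the family.

A measure $m$ on $I$ is \emph{conformal} for $\varphi$ if
\begin{equation}\label{eq:conformal}
m(TA)=\int_Ae^{\varphi}\,dm
\end{equation}
for all Borel sets $A$. The next lemma is a version, for functions of bounded variation, of the uniqueness theorems in \cite{DY,Tr}.

\begin{lemma}\label{lem:conformal}
In a bounded family, each $\varphi_\nu$ has a unique conformal probability measure $m_\nu$. It has full support and depends continuously on $\nu$. Moreover, $\sup_\nu m_\nu(L)\to0$ as the length of the interval $L$ tends to $0$.
\end{lemma}

\begin{proof}
Choose levels $n_k$ satisfying \eqref{eq:bounded}, with $n_{k+1}\ge n_k+N$. Call a probability measure \emph{$n$-conformal} if \eqref{eq:conformal} holds for $A\subset I\setminus T^{-1}I^n$. This condition gets stronger as $n$ increases.

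Let $n=n_k$ and $n'=n_{k+1}+N$, and let $m$ be $n'$-conformal for some $\varphi_\nu$. A tower of level $n'$ is made of at least two towers of level $n+N$. It therefore passes at least twice through each floor $F$ of level $n$, and consecutive passages are separated by at most $2^{N+1}$ returns to $I^n$. By \eqref{eq:osc} and \eqref{eq:bounded}, the Birkhoff sum between consecutive passages has modulus at most $K'=2^{N+1}K+V$. Thus every floor $F'\subset F$ of level $n'$ satisfies $m(F')\le m(F)/(1+e^{-K'})$. Iterating, we find $\varepsilon_n\to0$, independent of $\nu$, such that $n$-conformal measures give mass at most $\varepsilon_n$ to each floor of level $n$. A short enough interval meets at most two such floors, which gives the last assertion.

Now let $m_j$ be $j$-conformal for $\varphi_{\nu_j}$, with $\nu_j\to\nu$ and $m_j\to m$ in $\cP$. By the above, $m$ has no atoms. Since $I^j$ and $T^{-1}I^j$ are unions of $d$ floors of level $j$, every $u\in C([0,1])$ satisfies
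\[ \int u\circ T^{-1}\,dm_j=\int u\,e^{\varphi_{\nu_j}}\,dm_j+o(1). \]
The potentials are uniformly bounded and, for $x$ outside a countable set, $\varphi_{\nu_j}(x_j)\to\varphi_\nu(x)$ whenever $x_j\to x$. We can thus pass to the limit, and $m$ is conformal for $\varphi_\nu$. This proves existence: take $\nu_j=\nu$ and $m_j$ proportional to $\sum_{i<q}e^{S_i\varphi_\nu(0)}\delta_{T^i0}$, where $q$ is the return time of $0$ to $I^j$. It also proves continuity, once uniqueness is known.

Let $m$ be a conformal probability measure for $\varphi_\nu$, and let $n=n_k$. Each tower of level $n+N$ passes through each $I^n_\alpha$ at least once and at most $2^N$ times, so $m(I^n_\alpha)\asymp m(I^{n+N})$ for all $\alpha$. Fix points $x_\alpha\in I^n_\alpha$. By \eqref{eq:osc},
\[ m(T^jI^n_\alpha)\asymp e^{S_j\varphi_\nu(x_\alpha)}/Z_n, \]
where $Z_n$ is the sum of the numerators over all floors of level $n$. Hence $m$ has full support, and there is $C$ such that any two conformal probability measures satisfy $m\le Cm'$. If $m\neq m'$, let $t<1$ be maximal with $m'\ge tm$. Then $(m'-tm)/(1-t)$ is a conformal probability measure, so it dominates $m/C$. This contradicts the choice of $t$.
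\end{proof}

We call $m$ a \emph{solution} if $m=m_m$. In this case $h_m(x)=m([0,x])$ is a homeomorphism of $I$, and $f_m=h_m\circ T\circ h_m^{-1}$ satisfies, by \eqref{eq:conformal},
\begin{equation}\label{eq:realization}
\log Df_m(y)=\varphi_m(h_m^{-1}y)=(\psi+\chi_m)(h_m^{-1}y)-\Sigma y.
\end{equation}

\subsection{Cylinders}

Let $J=[x_0,x_0+a\delta)$, with $\delta>0$ and $a$ a positive integer. Suppose that the intervals $T^jJ$, $0\le j<q$, are disjoint, that each lies in some $I_\alpha$, and that $T^qx=x+\delta$ on $J$. We call their union $\cC$ a \emph{cylinder} with \emph{base} $J$, \emph{height} $q$ and \emph{modulus} $a$. It has a coordinate $s:\cC\to[0,1)$, given by
\[ s(T^jx)=(x-x_0)/(a\delta),\qquad x\in J,\quad 0\le j<q. \]
Its \emph{slices} are $\cC_l=s^{-1}[l/a,(l+1)/a)$, for $0\le l<a$, and we put $J_l=\cC_l\cap J$. The \emph{profile} of a function $\varphi$ on $\cC$ is
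\[ W(t)=\int_0^t\Phi,\qquad\text{where }\ \Phi(t)=S_q\varphi(x_0+ta\delta). \]
On $(0,1)$, the distribution $W''$ is the image under $s$ of the Stieltjes measure $d\varphi$.

The second part of the next lemma is a form of the classical fact that long compositions are almost M\"obius \cite{KV}.

\begin{lemma}\label{lem:cylinder}
Let $\varphi=\varphi_\nu$ belong to a bounded family, and put $m=m_\nu$ and $\mu=s_*(m|_\cC)$.
\begin{enumerate}[(i)]
\item For $x\in J_0$ and $l\le a$, we have $|S_{lq}\varphi(x)-aW(l/a)|\le V$. For $l<a$, we have $m(\cC_l)\asymp e^{aW(l/a)}m(\cC_0)$ and $m(\cC_l)/m(\cC)\asymp m(J_l)/m(J)$.
\item Let $0<t'<t''<1-1/a$, and suppose that $d\varphi=-\theta\Sigma\,m$ on $s^{-1}[t',t'']$ for some $\theta\in[0,1]$. Then $|\Phi(t')+\Phi(t'')-2\log\varrho|\le\Sigma^2\max_{j<q}m(T^jJ)$, where $\varrho>0$ satisfies
\[ |\varrho-1|\le e^V\,\frac{\mu[t',t'+1/a]+\mu[t'',t''+1/a]}{\mu[t',t'']}. \]
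\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in J_0$, we have $S_{lq}\varphi(x)=\sum_{i<l}\Phi(s(x)+i/a)$. The variation of $\Phi$ is at most $V$, which gives the first estimate. For $j<q$,
\[ S_{lq}\varphi(T^jx)-S_{lq}\varphi(x)=S_j\varphi(x+l\delta)-S_j\varphi(x), \]
and this has modulus at most $V$ if $l<a$. As $\cC_l=T^{lq}\cC_0$, the second estimate follows. For $A\subset J$, we have $\mu(s(A))=\int_A\sum_{j<q}e^{S_j\varphi}\,dm$, and the integrand varies on $J$ by a factor of at most $e^V$. This gives the third estimate.

Let $L=J\cap s^{-1}[t',t'']$ and $\varrho=m(L+\delta)/m(L)$. The last observation gives the bound on $|\varrho-1|$. If $T^jL=[x,y]$, integrating \eqref{eq:conformal} yields
\[ \frac{m(T^{j+1}L)}{m(T^jL)}=e^{(\varphi(x)+\varphi(y))/2}\,\frac{\sinh z_j}{z_j},\qquad z_j=\tfrac12\theta\Sigma\,m(T^jL). \]
We conclude by multiplying over $j<q$ and using $0\le\log(\sinh z/z)\le z^2/6$.
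\end{proof}

\section{Proof of the main results}

Both theorems will follow from one condition on the family of potentials. To state it, let $X$ be the disjoint union of $r$ copies of $[0,1]$, where $r\in\{1,2\}$. For $t,t'$ in the same component, put
\[ \Gamma(t,t')=\min(t,t')\big(1-\max(t,t')\big). \]
For $t,t'$ in different components, put $\Gamma(t,t')=0$ and $|t-t'|=\infty$. Thus $\Gamma$ is the Green function of $-d^2/dt^2$ with zero boundary values. Given $r$ disjoint cylinders, we regard their coordinates as one map into $X$, and their profiles as one function on $X$.

\begin{definition}[Window Condition]\label{def:window}
A bounded family satisfies the \emph{Window Condition} if, for each $k$, there are disjoint cylinders $\cC^1,\dots,\cC^r$ with a common modulus $a_k$, with coordinate $s_k$ and with bases $J^i$ contained in an interval $G$, such that the moduli and heights tend to infinity with $k$ and the following holds uniformly in $k$ and $\nu$.
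\begin{enumerate}[(W1)]
\item The profile of $\varphi_\nu$ satisfies $W(1)=O(1/a_k)$ on each cylinder.
\item $m_\nu(\cC^i_0)\asymp m_\nu(\cC^1_0)$ for all $i$, and $m_\nu(I\setminus\bigcup_i\cC^i)=O(m_\nu(\cC^1_0))$.
\item $m_\nu(\cC^i_l)\asymp m_\nu(J^i_l)/m_\nu(G)$ for all $i$ and $l$.
\item Each jump point $p$ of $\psi$ lies in $\bigcup_i\cC^i$, and $s_k(p)$ converges to an interior point $t_p$ of $X$.
\item With $\sigma_p$ the jump of $\psi$ at $p$, the function
\[ R(t)=P(t)+\tfrac\Sigma2\,\Gamma(t,t),\qquad\text{where }\ P(t)=-\sum_p\sigma_p\Gamma(t,t_p), \]
attains its maximum over $X$ at two distinct interior points $t^0,t^1$.
\end{enumerate}
\end{definition}

The next two propositions, proved in \S\ref{sc:genus} and \S\ref{sc:circle} respectively, show that this condition is typical.

\begin{proposition}\label{prop:genus}
Let $\pi$ have genus at least two. For a.e. $T=(\pi,\lambda)$ and every $b$ with sum $\Sigma>0$, there is a family with $\psi=0$ that satisfies the Window Condition and has $\partial\varphi_\nu=b$ for all non-atomic $\nu$.
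\end{proposition}

\begin{proposition}\label{prop:circle}
For a.e. $(\rho,\beta_2,\dots,\beta_\kappa)\in(0,1)^\kappa$, the following holds whenever $\sigma_1$, $\sigma_2$ and $\Sigma=\sum_i\sigma_i$ are positive. Let $T$ be the rotation by $\rho$, seen as an exchange of two intervals. Let $\psi=\sum_{i\ge2}\sigma_i\mathbf 1_{[\beta_i,1)}$, and let $\chi_\nu$ be the constant for which $\int\varphi_\nu\,dx=0$. Then the Window Condition holds with $r=1$, and the logarithm of the height of the $k$-th cylinder is $o(a_k)$.
\end{proposition}

\subsection{From the Window Condition to non-rigidity}

Assume the Window Condition. Given $x_*\in I$, we consider the equation
\begin{equation}\label{eq:homotopy}
m=m_\nu,\qquad \nu=\theta m+(1-\theta)\delta_{x_*},\qquad\theta\in[0,1].
\end{equation}
For $\theta=1$ it says that $m$ is a solution. For $\theta=0$ it describes a piecewise affine map with an extra break corresponding to $x_*$. For $\eta>0$ and $t\in X$, let $U_k(t)$ be the union of the slices on which $|s_k-t|\le\eta$.

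\begin{lemma}\label{lem:trap}
For every small enough $\eta>0$, there are $c>0$ and $k_0$ with the following property. Let $t_*\in\{t^0,t^1\}$, $k\ge k_0$ and $|s_k(x_*)-t_*|\le1/a_k$, and let $(\theta,m)$ satisfy \eqref{eq:homotopy}. If $\theta=0$ or $m(U_k(t_*))\ge1-\eta$, then
\[ m(U_k(t_*))\ge1-e^{-ca_k}. \]
\end{lemma}

\begin{proof}
We may treat the two values of $t_*$ separately. Put $W_*=P+\Sigma\,\Gamma(\cdot,t_*)$. For $t\ne t_*$, we have $2\Gamma(t,t_*)<\Gamma(t,t)+\Gamma(t_*,t_*)$, and hence
\[ W_*(t)<R(t)+\tfrac\Sigma2\Gamma(t_*,t_*)\le R(t_*)+\tfrac\Sigma2\Gamma(t_*,t_*)=W_*(t_*). \]
So $t_*$ is the only maximum point of $W_*$. The maximum is positive, since $W_*$ vanishes at the endpoints of $X$.

Choose an open interval $Y\ni t_*$, with closure in the interior of $X$, that contains no $t_p$ other than possibly $t_*$. Since $R$ is maximal at $t_*$, the function $P$ has no convex corner there. Thus $P$ and $W_*$ are concave on $Y$, and $R$ is strictly concave on $Y$. In particular,
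\begin{equation}\label{eq:signs}
(t_*-t)R'(t)>0\quad\text{and}\quad(t_*-t)W_*'(t)>0\qquad\text{for }t\in Y\setminus\{t_*\}.
\end{equation}
Take $\eta$ so small that $[t_*-\eta,t_*+\eta]\subset Y$ and that every continuous function within $2\Sigma\eta$ of $W_*$ has a positive maximum, attained only in $Y$. Define $c>0$ by
\[ 2c=W_*(t_*)-\max\{W_*(t):|t-t_*|\ge\eta/2\}. \]

Suppose that the conclusion fails along a sequence $k\to\infty$, for data $x_k,\theta_k,m_k$. Let $W_k$ be the profiles of the corresponding potentials and $\Phi_k$ their right derivatives. Passing to a subsequence, we may assume that $\theta_k\to\theta$, that $\mu_k=(s_k)_*m_k$ converges to a measure $\mu$ on $X$ of mass at most one, and that either $\theta=0$ or $\mu[t_*-\eta,t_*+\eta]\ge1-\eta$.

In the interior of $X$,
\[ W_k''=\sum_p\sigma_p\delta_{s_k(p)}-\Sigma\big(\theta_k\mu_k+(1-\theta_k)\delta_{s_k(x_k)}\big), \]
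and the boundary values of $W_k$ tend to zero by (W1). Therefore $W_k$ converges uniformly to
\begin{equation}\label{eq:limit}
W=P+\theta\Sigma\int\Gamma(\cdot,t)\,d\mu(t)+(1-\theta)\Sigma\,\Gamma(\cdot,t_*).
\end{equation}
Differentiating the Green representation of $W_k$, we also get $\Phi_k(t)\to W'(t)$ at every $t\in Y\setminus\{t_*\}$ that is not an atom of $\mu$.

As $\Gamma$ is $1$-Lipschitz in each variable and takes values in $[0,1/4]$, we have $|W-W_*|\le2\Sigma\eta$. So $M=\max W$ is positive and is attained only in $Y$. Since $W$ is concave on $Y$, it is attained exactly on an interval $[t_-,t_+]\subset Y$, possibly a point.

Apply Lemma \ref{lem:cylinder}(i) and (W2) to a slice where $W$ attains $M$. As this slice has mass at most one, $m_k(\cC^1_0)\le e^{-a_k(M-o(1))}$. The same two facts then give, uniformly in $i$ and $l$,
\begin{equation}\label{eq:deviation}
m_k(\cC^i_l)\le e^{a_k(W(l/a_k)-M+o(1))},\qquad m_k\Big(I\setminus\bigcup_i\cC^i\Big)\le e^{a_k(-M+o(1))},
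\end{equation}
where $l/a_k$ is taken in the $i$-th component of $X$. Hence $\mu$ is a probability measure on $[t_-,t_+]$.

We claim that $W=W_*$. Assuming this, \eqref{eq:deviation} and $M\ge2c$ give
\[ 1-m_k(U_k(t_*))\le(ra_k+1)e^{-a_k(2c-o(1))}\le e^{-ca_k} \]
for large $k$, a contradiction which proves the lemma.

The claim is clear if $\theta=0$, so let $\theta>0$. On $Y$ we have $W''\le-\theta\Sigma\mu$, and $W$ is constant on $[t_-,t_+]$. Thus $\mu$ is carried by $\{t_-,t_+\}$. Suppose that it has an atom at a point $t\neq t_*$. Choose $t'<t<t''$ such that $[t',t'']\subset Y\setminus\{t_*\}$ contains no other atom. For large $k$, Lemma \ref{lem:cylinder}(ii) applies to $[t',t'']$. The number $\varrho$ tends to $1$, because $t$ is an atom of $\mu$ while $t'$ and $t''$ are not. The error term tends to $0$ by Lemma \ref{lem:conformal}, because the length of a base is at most the inverse of the height. We obtain $W'(t')+W'(t'')=0$, that is,
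\begin{equation}\label{eq:balance}
W'(t^-)=-W'(t^+)=\tfrac12\theta\Sigma\,\mu\{t\}>0.
\end{equation}
It follows that $t_-=t_+=t$ and $\mu=\delta_t$. The mean of the two one-sided derivatives of $\Gamma(\cdot,t)$ at $t$ is $\frac12-t$, which is the derivative of $t\mapsto\frac12\Gamma(t,t)$. So \eqref{eq:limit} and \eqref{eq:balance} yield
\[ \theta R'(t)+(1-\theta)W_*'(t)=0, \]
contradicting \eqref{eq:signs}. Hence $\mu=\delta_{t_*}$, and $W=W_*$ by \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:giet} and \ref{thm:circle}]
Conjugating by the reflection $x\mapsto1-x$, and restoring right continuity, reverses both rows of $\pi$ and preserves $\lambda$ and the genus. It changes the sign of the boundary, up to relabelling. On the circle, it changes the type $(\rho,\beta,\sigma)$ into $(-\rho,-\beta,-\sigma)$. We may therefore assume $\Sigma>0$. On the circle we may also assume, after relabelling and translating, that $\sigma_1,\sigma_2>0$ and $\beta_1=0$.

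Take the family given by Proposition \ref{prop:genus} or \ref{prop:circle}. By \eqref{eq:realization}, each solution $m$ gives a map $f_m$ conjugate to $T$, with $D\log Df_m=-\Sigma$ and with the required boundary or type. Note that on the circle the break at $0$ has size $\Sigma-\sum_{i\ge2}\sigma_i=\sigma_1$.

Fix $\eta<\frac12\min(1,|t^0-t^1|)$ and $c,k_0$ as in Lemma \ref{lem:trap}, so that $U_k(t^0)$ and $U_k(t^1)$ are disjoint. For $e\in\{0,1\}$ and large $k$, the set $\{|s_k-t^e|\le1/a_k\}$ is a finite union of non-degenerate compact intervals. Their lengths tend to zero, and their union contains an orbit segment whose length tends to infinity. Hence any given open interval contains one of them when $k$ is large. Passing to a sparse enough subsequence of windows and taking nested intervals, we find for every $\omega\in\{0,1\}^{\mathbb N}$ a point $x_\omega$ with
\[ |s_k(x_\omega)-t^{\omega_k}|\le1/a_k\qquad\text{for all }k. \]
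We may assume that Lemma \ref{lem:trap} applies to all these windows and that $e^{-ca_k}<\eta$.

We claim that for every $\omega$ there is a solution $m$ such that, for all $k$,
\begin{equation}\label{eq:choice}
m(U_k(t^{\omega_k}))\ge1-e^{-ca_k}.
\end{equation}
Let $\cZ\subset[0,1]\times\cP$ be the compact set of pairs satisfying \eqref{eq:homotopy} with $x_*=x_\omega$. Let $\cZ_j$ be the subset where \eqref{eq:choice} holds for all $k\le j$. The measures occurring in $\cZ$ have no atoms, so the left-hand side of \eqref{eq:choice} is continuous on $\cZ$. By Lemma \ref{lem:trap}, it omits the values in $[1-\eta,1-e^{-ca_k})$. Thus $\cZ_j$ is open and closed in $\cZ$. By the same lemma, it contains the point of $\cZ$ with $\theta=0$.

Choose a continuous function $\Theta:[0,1]\times\cP\to[0,1]$ equal to $1$ on $\cZ_j$ and to $0$ on $\cZ\setminus\cZ_j$. By the Schauder--Tychonoff theorem, the map
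\[ (\theta,m)\longmapsto\big(\Theta(\theta,m),\ m_{\theta m+(1-\theta)\delta_{x_\omega}}\big) \]
has a fixed point, which belongs to $\cZ$. If it were outside $\cZ_j$, it would have $\theta=0$, which is impossible. So it lies in $\cZ_j$ and has $\theta=1$. The compact sets $\cZ_j\cap\{\theta=1\}$ are therefore non-empty and decreasing, and the claim follows.

Choose a continuum of sequences $\omega$, any two of which differ at infinitely many places, and a solution satisfying \eqref{eq:choice} for each. Let $m,m'$ correspond to distinct sequences $\omega,\omega'$, and put $h=h_{m'}\circ h_m^{-1}$. Whenever $\omega_k\neq\omega_k'$, the set $U=U_k(t^{\omega_k})$ satisfies
\[ m(U)\ge1-e^{-ca_k},\qquad m'(U)\le e^{-ca_k}. \]
Hence $m$ and $m'$ are mutually singular, so $Dh=0$ almost everywhere.

For such $k$, some slice $\cC^i_l\subset U$ has $m(\cC^i_l)\ge1/(2a_k)$. By (W3), the relative length of $h_m(J^i_l)$ in $h_m(G)$ is at least a constant times $1/a_k$. After applying $h$, it is $O(e^{-ca_k})$. A quasisymmetric map distorts relative lengths at most polynomially, so $h$ is not quasisymmetric.

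On the interval, $h$ is the only conjugacy between $f_m$ and $f_{m'}$, because a conjugacy fixes $0$, whose orbit is dense. This proves Theorem \ref{thm:giet}.

On the circle, let $q$ be the height of the cylinder. One of the $q$ intervals forming the slice above has $m$-measure at least $1/(2a_kq)=e^{-o(a_k)}$ and $m'$-measure at most $e^{-ca_k}$. So $h^{-1}$ is not H\"older continuous and, by symmetry, neither is $h$. Finally, every conjugacy has the form $y\mapsto h_{m'}(h_m^{-1}(y)+t)$. If it is a $C^1$ diffeomorphism, it maps breaks to breaks, so the rotation by $t$ preserves the finite set $\{0,\beta_2,\dots,\beta_\kappa\}$. We may assume that $\beta_2,\dots,\beta_\kappa$ are irrational, and then $t=0$. Since $h$ is singular, there is no $C^1$ conjugacy.
\end{proof}

\subsection{The Window Condition on the circle}\label{sc:circle}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
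We first find positions $t_2,\dots,t_\kappa\in(0,1)$ for which (W5) holds. Let $\sigma^+>0$ be the sum of the positive $\sigma_i$ with $i\ge2$, and let $\zeta_0=\frac12\min(\sigma_1,\sigma^+)$. For $0<\zeta<\zeta_0$, put
\[ u=\zeta/\sigma_1,\qquad u'=u+\zeta/\sigma^+. \]
Set $t_i=u$ if $\sigma_i<0$, and $t_i=u'$ if $\sigma_i>0$. Let $\Lambda$ be the tent function supported on $[0,u']$ with peak $\Lambda(u)=\zeta$, and let
\[ Q(t)=\tfrac\Sigma2\,|t-u|\,(1-|t-u|). \]
The functions $R$ and $Q+\Lambda$ have the same second derivative on $(0,1)$, namely $-\Sigma+(\Sigma-\sigma_1-\sigma^+)\delta_u+\sigma^+\delta_{u'}$, and each takes equal values at $0$ and $1$. Hence they differ by a constant.

The maximum of $Q+\Lambda$ on $[u',1]$ is $\Sigma/8$, attained at $u+\frac12\in(u',1)$. Its maximum on $[0,u']$ depends continuously on $\zeta\in(0,\zeta_0]$ and tends to $0$ with $\zeta$. For $\zeta=\zeta_0$ it exceeds $\Sigma/8$: one endpoint of $[0,u']$ is then at distance $\frac12$ from $u$, and there $Q=\Sigma/8$ and $Q'=0$, while $\Lambda$ increases linearly towards the interior. So for some $\zeta<\zeta_0$ both maxima equal $\Sigma/8$. As $Q(0),Q(u')<\Sigma/8$, we get (W5).

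Now write $\rho=[0;A_1,A_2,\dots]$, with convergents $p_n/q_n$. The Denjoy--Koksma inequality \cite{He} gives
\begin{equation}\label{eq:DK}
S_{q_n}\varphi_\nu=O(1).
\end{equation}
Just before the last arrow of a run of arrows of the same type, the two return times are $q_n$ and $q_{n+1}-q_n$ for some $n$, and the next two arrows have a positive matrix. So the family is bounded.

For a.e. $\rho$ we have $\log q_n=O(n)$, and $A_{n+1}\ge n\log n$ for infinitely many even $n$ \cite[Theorems 30 and 31]{Kh}. By Weyl's metric equidistribution theorem, for a.e. $(\beta_i)$ the points $q_n(\beta_2,\dots,\beta_\kappa)$ are equidistributed in $\T^{\kappa-1}$ along these $n$. We keep a subsequence along which they converge to $(t_2,\dots,t_\kappa)$.

For $n$ in this subsequence, put $q=q_n$, $a=A_{n+1}$ and $\delta=q\rho-p_n>0$. Then $\log q=o(a)$. The points $j\rho$, $0\le j<q$, cut the circle into arcs of lengths $\delta'$ and $\delta'+\delta$, where $\delta'=|q_{n-1}\rho-p_{n-1}|$ lies between $a\delta$ and $(a+1)\delta$. Therefore $J=[0,a\delta)$ is the base of a cylinder $\cC$ of height $q$ and modulus $a$, and the arcs $T^j[0,(a+2)\delta)$, $0\le j<q$, cover the circle. In particular,
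\[ I\setminus\cC\subset T^{aq}\cC_0\cup T^{(a+1)q}\cC_0,\qquad aq\delta=1+O(1/a). \]
Since $aq=q_{n+1}-q_{n-1}$, both $S_{aq}\varphi_\nu$ and $S_{(a+1)q}\varphi_\nu$ are $O(1)$ by \eqref{eq:DK}. This gives (W2), and (W1) by Lemma \ref{lem:cylinder}(i). By (W2) we have $m_\nu(\cC)\asymp1$, so the same lemma gives (W3) with $G=J$.

Finally, if $x=T^jy$ with $0\le y<(a+2)\delta$ and $0\le j<q$, then modulo $1$
\[ qx=qy+j\delta=y/(a\delta)+O(1/a). \]
Since $q\beta_i\to t_i\in(0,1)$, the point $\beta_i$ eventually lies in $\cC$, and its coordinate tends to $t_i$. This is (W4).
\end{proof}

\subsection{The Window Condition in higher genus}\label{sc:genus}

\begin{proof}[Proof of Proposition \ref{prop:genus}]
We take $r=2$. Since $\psi=0$, condition (W4) is empty, and (W5) holds with $t^0,t^1$ the midpoints of the two components of $X$. It remains to construct a bounded family and cylinders satisfying (W1)--(W3).

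\medskip\noindent\emph{Step 1: a path producing two cylinders.}
By a theorem of Rauzy (see \cite{Vi}), the Rauzy class of $\pi$ contains a permutation $\pi^*$ with top row $\sA\cdots\sZ$ and bottom row $\sZ\cdots\sA$. Call the other letters \emph{middle letters}. If they had the same order in both rows, $\Omega_{\pi^*}$ would have rank two. As $g\ge2$, there is a middle letter $\sB$ that is followed by different sets of middle letters in the two rows.

Write the bottom row of $\pi^*$ as $\sZ\,w\,\sB\,w'\sA$. Let $\pi'$ have the same top row and the bottom row $\sZ\,w'\sA\,w\,\sB$. It is obtained from $\pi^*$ by top arrows. Consider the following paths.
\begin{itemize}
\item The loop $\gamma_1$ of bottom arrows at $\pi'$, in which $\sB$ wins once against each letter following it in the top row.
\item The path $\gamma_0$ of top arrows from $\pi'$ to $\pi^*$, in which $\sZ$ wins once against each letter of $w\,\sB$.
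\item The loop $\gamma_2$ of bottom arrows at $\pi^*$, in which $\sA$ wins once against every other letter.
\end{itemize}
Let $\xi_1,\xi_2\in H_{\pi'}$ be the opposites of the columns $\sB$ and $\sA$ of $\Omega_{\pi'}$. Then $\xi_1$ is the indicator vector of the losers of $\gamma_1$, and $\xi_2$ is that of the letters of $\sZ\,w'$. Consequently, $B_{\gamma_0}\xi_2$ is the indicator vector of the losers of $\gamma_2$. By the choice of $\sB$, the vectors $\xi_1$ and $\xi_2$ are linearly independent. Their span $D$ is contained in its symplectic orthogonal
\[ D^\perp=\{v\in H_{\pi'}:v_\sA=v_\sB=0\}. \]

Suppose that the path of $T$ follows $\gamma_1^a\gamma_0\gamma_2^a$, and let $n_0<n_1<n_2<n_3$ be the levels delimiting these three pieces. The return map to $G=I^{n_0}$ translates $I^{n_0}_\sB$ to the right by the total length $\delta$ of the losers of $\gamma_1$. So the rightmost part $J^1$ of $I^{n_0}_\sB$, of length $a\delta$, is the base of a cylinder $\cC^1$ of modulus $a$. At level $n_1$, the intervals of the losers fill $J^1_0$. The tower of a loser $\alpha$ first crosses $\cC^1$ and then follows the tower $\alpha$ of level $n_0$.

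In the same way, $\gamma_2^a$ gives a cylinder $\cC^2$ of modulus $a$ with base $J^2\subset I^{n_2}_\sA$. The letter $\sA$ neither wins nor loses between the levels $n_0$ and $n_2$, so its tower is the same at both. Hence $\cC^1$ and $\cC^2$ lie in different towers of level $n_0$, and are disjoint.

\medskip\noindent\emph{Step 2: the full-measure set.}
Choose a positive-measure set $F^-$ of data $\tau$ on which $C^-(\pi',\tau)$ is bounded, and a Lagrangian $L_0^-$ in the support of the distribution of $E^u(\pi',\tau)$, $\tau\in F^-$. Similarly, choose a positive-measure set $F^+$ of lengths on which $C^+(\pi^*,\cdot)$ is bounded, and $L_0^+$ in the support of the distribution of $E^s(\pi^*,\cdot)$ on $F^+$.

By twisting, there is a loop $\gamma_-$ at $\pi'$, with positive matrix, such that $L^-=B_{\gamma_-}L_0^-$ meets $D$ trivially. The space $(L^-\cap D^\perp)+D$ is isotropic. So there is a loop $\gamma_+$ at $\pi^*$, with positive matrix, such that $L^+=(B_{\gamma_+}B_{\gamma_0})^{-1}L^+_0$ meets this space trivially. There is then $K_1$ such that, for all $v\in\R^\A$ and $y\in\R^2$,
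\begin{equation}\label{eq:transverse}
|v|+|y|\le K_1\Big(\dist(v,L^-)+|v_\sA|+|v_\sB|+\dist(v+y_1\xi_1+y_2\xi_2,L^+)\Big).
\end{equation}
Indeed, the expression in parentheses is a seminorm. If it vanishes, then $v\in L^-\cap D^\perp$, so $v+y_1\xi_1+y_2\xi_2=0$ by the choice of $\gamma_+$. Thus $v\in L^-\cap D=\{0\}$, and $y=0$.

After increasing $K_1$, inequality \eqref{eq:transverse} persists when $L_0^\pm$ are replaced by nearby subspaces. We shrink $F^\pm$, keeping their measures positive, so that $L_0^-$ and $L_0^+$ may be replaced by $E^u$ and $E^s$ at any points of $F^-$ and $F^+$.

For $a\ge1$, consider the triples $(\pi',\lambda,\tau)$ with $\tau\in F^-$ whose forward path begins with
\[ \gamma_-\,\gamma_1^a\,\gamma_0\,\gamma_2^a\,\gamma_+ \]
and whose length vector at the end of this path belongs to $F^+$. They form a product set of positive measure. By conservativity and ergodicity, almost every orbit visits each of these countably many sets infinitely often.

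By Fubini's theorem, for a.e. $\lambda$ we can fix $\tau$ such that the orbit of $(\pi,\lambda,\tau)$ has this property and the objects of \S\ref{sc:oseledets} are defined along it. We denote them at level $n$ by $E^s_n$, $E^u_n$ and $C^\pm_n$. For each large $a$ we select one visit, at levels tending to infinity with $a$. It gives levels $n_-<n_0<\dots<n_3<n_+$, where $n_\pm$ are the ends of the whole path, and the two cylinders of Step 1. Their heights tend to infinity. None of these choices depends on $b$.

\medskip\noindent\emph{Step 3: the potentials.}
We use the method of correction by a piecewise constant function from \cite{MMY05} (see also \cite{GU}). The vector $b-\partial(-\Sigma x)$ has zero sum, so it equals $\partial\chi^0$ for some $\chi^0\in\R^\A$. Put $\varphi^0_\nu(x)=\chi^0(x)-\Sigma\,\nu([0,x])$. If $\nu$ has no atoms, then $\nu([0,x])-x$ is continuous and vanishes at $0$ and $1$, so $\partial\varphi_\nu^0=b$.

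Let $v_n^0\in\R^\A$ be the vector of Lebesgue means of $S(n)\varphi^0_\nu$ on the intervals $I^n_\alpha$. It depends continuously on $\nu$, and $S(n)\varphi^0_\nu=v^0_n+O(1)$ by \eqref{eq:osc}. Invariance of the boundary gives $\partial v^0_n=O(1)$ for non-atomic $\nu$, and hence for all $\nu$ by density. Thus the orthogonal projection $\hat v_n$ of $v^0_n$ on $H_{\pi^n}$ satisfies $\hat v_n=v^0_n+O(1)$, and
\[ e_n:=\hat v_{n+1}-B_{n,n+1}\hat v_n=O(1). \]
Define $\chi^1_\nu\in E^u_0$ by the identity
\[ \hat v_0+\chi^1_\nu=-\sum_{j\ge0}B_{0,j+1}^{-1}e_j\qquad\text{in }H_\pi/E^s_0. \]
The series converges uniformly in $\nu$, so $\chi^1_\nu$ is continuous in $\nu$. Set $\varphi_\nu=\varphi_\nu^0+\chi_\nu^1$. This is a family of potentials, and $\partial\varphi_\nu=b$ for non-atomic $\nu$.

The vector $v_n$ of means of $S(n)\varphi_\nu$ is within $O(1)$ of
\[ \hat v_n+B_{0,n}\chi^1_\nu=B_{0,n}(\hat v_0+\chi^1_\nu)+\sum_{j<n}B_{j+1,n}e_j, \]
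which equals $-\sum_{j\ge n}B_{n,j+1}^{-1}e_j$ modulo $E^s_n$. These two expressions show that
\begin{equation}\label{eq:cones}
\dist(v_n,E^u_n)=O(C_n^-),\qquad \dist(v_n,E^s_n)=O(C_n^+).
\end{equation}

\medskip\noindent\emph{Step 4: boundedness and \textup{(W1)}.}
Consider one of the selected visits. Put $v=v_{n_0}$ and $y_i=aW^i(1)$, where $W^i$ is the profile of $\varphi_\nu$ on $\cC^i$. Since $W^i(1)$ is the mean of $S(n_0)\varphi_\nu$ on $J^i$,
\[ v_\sB=y_1/a+O(1),\qquad v_\sA=y_2/a+O(1). \]
By Lemma \ref{lem:cylinder}(i), the Birkhoff sum along a crossing of $\cC^i$ is $y_i+O(1)$. The description of the towers in Step 1 then gives $v_{n_1}=v+y_1\xi_1+O(1)$ and
\[ v_{n_3}=B_{\gamma_0}(v+y_1\xi_1+y_2\xi_2)+O(1). \]
Moreover, $v=B_{\gamma_-}v_{n_-}+O(1)$ and $v_{n_+}=B_{\gamma_+}v_{n_3}+O(1)$.

Apply \eqref{eq:transverse} with $E^u_{n_-}$ and $E^s_{n_+}$ in place of $L_0^-$ and $L_0^+$. Both distances there are $O(1)$, by \eqref{eq:cones} and the choice of $F^\pm$. We get
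\[ |v|+|y|\le 2K_1|y|/a+O(1). \]
For $a\ge4K_1$, this gives $v=O(1)$ and $y=O(1)$, which proves (W1). It also shows that $S(n)\varphi_\nu=O(1)$ for $n\in\{n_-,n_0,n_3\}$. As $B_{\gamma_+}$ is positive, \eqref{eq:bounded} holds at the levels $n_3$, so the family is bounded.

\medskip\noindent\emph{Step 5: \textup{(W2)} and \textup{(W3)}.}
Let $m=m_\nu$. For $x\in I^n$, let $Z_n(x)$ be the sum of $e^{S_j\varphi_\nu(x)}$ over all $j\geq0$ smaller than the return time of $x$. Each tower of level $n_0$ passes through each tower of level $n_-$ at least once and a bounded number of times. Since $S(n_-)\varphi_\nu=O(1)$, estimate \eqref{eq:osc} gives
\[ Z_{n_0}(x)\asymp\sum_\alpha Z_{n_-}(x_\alpha)\qquad\text{for all }x\in G, \]
where the points $x_\alpha\in I^{n_-}_\alpha$ are fixed. For a Borel set $A\subset G$, let $\widehat A$ be the union of the orbits of its points before they return to $G$. Then $m(\widehat A)=\int_AZ_{n_0}\,dm$ and $\widehat G=I$, so
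\begin{equation}\label{eq:towers}
m(\widehat A)\asymp m(A)/m(G).
\end{equation}
Taking $A=J^i_l$ gives (W3).

Let $G'=\big(G\setminus(J^1\cup J^2)\big)\cup J^1_0\cup J^2_0$. It contains $I^{n_3}$, and hence $I^{n_+}$. Under the return map to $G$, the base $J^i$ can be entered only through $J^i_0$. So a return to $G'$ is either a single return to $G$ or a complete crossing of one cylinder. In both cases the Birkhoff sum is $O(1)$.

By Step 1, a tower of level $n_3$ makes a bounded number of visits to $G'$. The tower $\sZ$ of level $n_3$ has itinerary $\sA^a\sB^a\sZ$ at level $n_0$, and visits both $J^1_0$ and $J^2_0$. Since $B_{\gamma_+}$ is a fixed positive matrix, every tower of level $n_+$ makes a bounded number of visits to $G'$, including at least one to each $J^i_0$. By conformality,
\[ m(G')\asymp m(I^{n_+})\asymp m(J^1_0)\asymp m(J^2_0). \]
As $I\setminus(\cC^1\cup\cC^2)\subset\widehat{G'}$, condition (W2) follows from \eqref{eq:towers}.
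\end{proof}

\end{document}
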